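\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\title{Categorification of the quantum invariant of 3-manifolds\\
at a fifth root of unity, with cobordism maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\AA{\mathbb A}
\def\Gm{\mathbb G_m}
\def\Sp{\mathbb S}
\def\cO{\mathcal O}
\def\cK{\mathcal K}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\lra{\longrightarrow}
\def\tr{\mathrm{tr}}
\def\Res{\mathrm{Res}}
\def\Spec{\mathrm{Spec}\,}
\def\ol{\overline}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
To any closed 3-manifold we assign a finite-dimensional graded vector space
whose Euler characteristic is the Witten--Reshetikhin--Turaev invariant at a
fifth root of unity. To a four-dimensional cobordism with a framed arc we
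assign a linear map, defined up to a nonzero scalar. The resulting functor
takes connected sum to tensor product and orientation reversal to duality,
and it has a surgery exact triangle. This proves Khovanov's conjecture on
closed 3-manifolds and their cobordisms for the first nontrivial prime,
in characteristic zero and up to scalars.
\end{abstract}

\section{A homology of 3-manifolds}

{\bf Introduction.} Crane and Frenkel [CF] predicted that the quantum
invariants of 3-manifolds [W], [RT] come from a four-dimensional theory.
Khovanov [Kh2, Section 4] turned this into a conjecture at a root of unity
of prime order $p$, and introduced hopfological algebra as a first step
towards it. For a closed 3-manifold $M$ the conjecture asks for a
finite-dimensional object $\Theta(M)$ whose class in the Grothendieck ring is
the normalized invariant $\tau(M)$. Connected sum should go to tensor product,
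orientation reversal to duality and the sphere to the unit. Decorated
four-dimensional cobordisms should induce morphisms. The first prime for which
$\tau$ is nontrivial is $p=5$, and we construct the theory in this case.

Let $A$ be a primitive tenth root of unity and $\zeta=A^2$. Present $M$ by
surgery on a framed link whose linking matrix has $b_+$ positive and $b_-$
negative eigenvalues. In terms of the Kauffman bracket [BHMV],
\begin{equation}\label{tau}
\tau(M)=A^{2b_+-9b_-}\langle\omega,\dots,\omega\rangle,\qquad
\omega=\frac{1-(\zeta+\zeta^{-1})V}{1-\zeta^{-1}},
\end{equation}
where $V$ keeps a component and $1$ erases it. This is the $SO(3)$, or
Fibonacci, invariant, normalized by $\tau(S^3)=1$ and
$\tau(S^1\times S^2)=1-\zeta$.

All manifolds are smooth, connected and oriented. A closed 3-manifold comes
with an embedded ball, and a cobordism with a framed arc joining the two
balls. We fix a field $k$ of characteristic zero.

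\begin{theorem}\label{main}
To each closed 3-manifold $M$ there is assigned a finite-dimensional
$\Z$-graded $k$-vector space $\Theta(M)$, and to each cobordism $W$ from $M$
to $M'$ a linear map $\Theta(W):\Theta(M)\to\Theta(M')$, defined up to a
nonzero scalar, with the following properties.
\begin{enumerate}
\item $\sum_d A^d\dim\Theta_d(M)=\tau(M)$, and $\Theta(S^3)=k$.
\item Up to nonzero scalars, $\Theta$ is a functor. The degree of $\Theta(W)$
is
$$\tfrac12\big(7\chi(W)+11\sigma(W)+7b_1(M')-7b_1(M)\big).$$
\item There are isomorphisms
$\Theta(M_1\# M_2)\cong\Theta(M_1)\otimes\Theta(M_2)$ which commute, up to
nonzero scalars, with cobordisms in both variables.
\item The product cobordism induces an isomorphism of $\Theta(-M)$ with
$\Theta(M)^*$ shifted up by $7b_1(M)$.
\item The three 2-handle cobordisms associated with surgeries of framings $m$
and $m+1$ on a knot in $M$ induce an exact triangle
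$$\Theta(M)\lra\Theta(M_m)\lra\Theta(M_{m+1})\lra\Theta(M).$$
\end{enumerate}
\end{theorem}

Two base categories are proposed in [Kh2], one in characteristic $p$ and one
in characteristic zero. The second is the stable category of the Taft
algebra. If $\zeta\in k$, we land in it by sending a line of degree one to the
invertible object $T^{-1}V_0\{-2\}$, in the notation used there. The class of
this object is $-\zeta^{-2}=A$.

Theorem~\ref{main} falls short of the whole conjecture. We do not treat $p>5$
or characteristic $p$, we do not fix the scalars, and we do not construct the
triangulated categories that should be attached to surfaces.

\vspace{0.1in}

{\bf Earlier work.} Hopfological algebra has led to categorifications of
quantum $\mathfrak{sl}_2$ [KQ], [EQ] and of link polynomials [QS], [QRSW] at
prime roots of unity. We know of no construction in the literature that
reaches closed 3-manifolds and their cobordisms.

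We take a different route, suggested by physics. Dedushenko, Gukov, Nakajima,
Pei and Ye [DGNPY] obtain the Fibonacci modular data from the simplest
Argyres--Douglas theory, whose curve is the cuspidal cubic. The combination
$7\chi+11\sigma$ is the anomaly of that theory on a 4-manifold [MN]. The role
of the cuspidal cubic in Dehn surgery was seen earlier by Lekili and
Perutz [LP].

We start from the coherent sheaf model of Khovanov homology due to Cautis and
Kamnitzer [CK1], in the version [CK2] with one variable for each component.
In Section~2 we deform it so that the unknot gives the ring of the affine
cusp. The mechanism is that of cosection localization [KL] and singular
support [AG], and the description of a meridian by a tautological bundle is
familiar from [GNR], [OR]. In Section~3 we add the point at infinity and
integrate each component over the projective cubic. This plays the role of
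the link surgery formula of [MO]. In Section~4 we show that handlebodies are
rigid, adapting the argument of Khovanov [Kh1] and Bar-Natan [BN] for
tangles. Section~5 deduces naturality, which for Heegaard Floer homology is
the subject of [JTZ], and then functoriality from Juh\'asz's presentation of
the cobordism category [J].

\vspace{0.1in}

{\bf Conventions.} Functors and fibre products are derived. All algebraic
objects are $\Gm$-equivariant, and $q$ raises the weight by one. The
\emph{degree} of an element of cohomological degree $h$ and weight $w$ is
$5h+2w$. A \emph{periodic complex} is a dg module over $k[\hbar^{\pm1}]$,
where $\hbar$ has $h=2$ and $w=-5$. For periodic complexes there is a shift
$\{n\}$ raising the degree by $n$, with
$$q=\{2\},\qquad [1]=\{-5\}.$$
The cohomology of a periodic complex of vector spaces, taken modulo
$\hbar-1$, is a vector space graded by the degree. Since $A^5=-1$, the sum in
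Theorem~\ref{main}(1) is additive in distinguished triangles.

\section{Links and the affine cusp}

{\bf Lattices.} Let $z$ have weight one, and put $x=z^2$, $y=z^3$ and
$R=k[z^2,z^3]$. The curve $C=\Spec R\cup\{\infty\}$ is the cuspidal cubic.
Write $E_0$ for $R$ viewed as a free $k[x]$-module with basis $1,y$, and
$\phi$ for multiplication by $y$ on it.

Our link diagrams are unoriented, have the blackboard framing, and lie to the
right of a vertical line, the \emph{wall}. Each component has a label in a
finite set $S$. Labels may be repeated or unused. Put
$$B=B_S=\Spec k[x_s:s\in S],\qquad \Delta=\prod_{s\in S}(x-x_s),$$
with $x_s$ of weight two. Suppose a horizontal line meets the diagram in
points labelled $s_1,\dots,s_n$, read from the wall. To this line we attach
the space $Y\to B$ of chains of $k[x]$-lattices
$$E_0\supset E_1\supset\dots\supset E_n$$
in which $E_{i-1}/E_i$ is a line supported at $x=x_{s_i}$. It is a tower of
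$\PP^1$-bundles, with line bundles $\ell_i=q^{1-i}E_{i-1}/E_i$. We also write
$Y$ for the space attached to an initial segment of the word. A chain is
\emph{stable} if all $E_i$ are preserved by $\phi$, that is, are ideals of $R$.

In a full word each label $s$ occurs an even number $2n_s$ of times. The
lattice $\prod(x-x_s)^{-n_s}E_n$ defines a map from $Y$ to the Quot scheme $Q$
of sublattices of $\Delta^{-N}E_0$, for $N\gg0$. This scheme is smooth, and
$E_0$ is a section $B\to Q$. A \emph{kernel} from $Y$ to $Y'$ is a complex on
$Y\times_QY'$, or equivalently a functor linear over $Q$ [BFN]. Kernels carry
formal shifts $\{n\}$, and we disregard shifts of total degree zero. In a
product of kernels or tangles the rightmost factor is the lowest.

\vspace{0.1in}

{\bf Kernels.} If $s_i=s_{i+1}=s$, let $Y^\cup\subset Y$ be the divisor
$E_{i+1}=(x-x_s)E_{i-1}$. Forgetting $E_i,E_{i+1}$ and dividing the later
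lattices by $x-x_s$ makes it a $\PP^1$-bundle over the space of the shorter
word. On it $\ell_i\ell_{i+1}\cong q^2$, and its normal bundle is
$q^{-1}\ell_{i+1}\ell_i^{-1}$. The cup and the cap are the following line
bundles on this correspondence:
$$\cup_i=\ell_{i+1},\qquad \cap_i=\ell_i^{-1}.$$

For a crossing of strands $i,i+1$ with labels $a\ne b$, let
$X\subset Y\times_BY'$ consist of the pairs of chains that differ only in the
$i$-th term. It is the blow-up of $Y$, and of $Y'$, along the locus where
$x_a=x_b$ and $E_{i+1}=(x-x_a)E_{i-1}$. Let $X_{ex}$ be the exceptional
divisor. The divisor of $x_a-x_b$ is the sum of $X_{ex}$ and the zero locus of
$E_i'/E_{i+1}\to E_{i-1}/E_i$. Hence
\begin{equation}\label{exc}
\cO(X_{ex})\cong q^{-1}\ell'_{i+1}\ell_i^{-1}.
\end{equation}
The positive and the negative crossing are
$$\sigma_i=\cO_X(X_{ex})\{1\},\qquad \sigma_i^{-1}=\cO_X\{-1\}.$$
For equal labels we restrict these to $x_a=x_b$. We also allow a \emph{mark}
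$\ell_i^{\pm1}$ on the $i$-th strand, which means tensoring by that bundle.

Up to normalization these are the kernels of [CK1], [CK2]. We check the
relations, since the exact shifts matter.

\begin{prop}\label{kernels}
(a) The kernels satisfy the relations of framed tangles. A positive curl is
the shift $q^{-1}$.

(b) $\ell_{i+1}\cong\sigma_i\ell_i\sigma_i$.

(c) For a circle labelled $s$, the kernel
$\cap_{n+1}\ell_{n+1}\cup_{n+1}\{3\}$ is tensoring by $q^{-n}E_n|_{x=x_s}$.

(d) $\cap_i\{3\}$ is right adjoint to $\cup_i$.

\noindent The isomorphisms are natural in $E_0$.
\end{prop}

\emph{Proof:} It suffices to treat the local picture, with distinct labels on
distinct arcs, relative to the lattices on its left and right. The general
case follows by base change. Both sides of each relation will be shifted
sheaves. Such an object on $Y\times_QY'$ is determined by its direct image on
$Y\times_BY'$, so we may compute there.

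Sending $E_n$ to $E_0/E_n$ is a smooth map to $\mathfrak{gl}_n/GL_n$. It
identifies $Y$ and $X$ with the pullbacks of the Grothendieck resolution and
of the correspondence of [BR]. By [BR, Sections 1 and 2], $\cO_X$ is
invertible, and both sides of the braid relation are the structure sheaf of
the closure of the graph of the permutation. The inverse of $\cO_X$ is its
adjoint $\omega_{X/Y}=\cO_X(X_{ex})$. This gives the second and third
Reidemeister moves, and (\ref{exc}) gives (b). Distant elementary tangles
clearly commute.

In a zigzag the two divisors meet transversally in a copy of the smaller
space. The line bundle is $\ell_2\ell_2^{-1}$ or $\ell_3\ell_1^{-1}$, and both
are trivial there.

The four kernels $\sigma_2^{\pm1}\cup_1$ and $\sigma_1^{\pm1}\cup_2$ are line
bundles on the same copy of $X$. Let $\ell_0$ be the bundle on the source and
$\ell_1,\ell_2,\ell_3$ those on the target. Comparing determinants gives
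$q^2\ell_0\cong\ell_1\ell_2\ell_3$. By (\ref{exc}),
$$\sigma_2\cup_1\cong\ell_3\{-1\}\cong\sigma_1^{-1}\cup_2,\qquad
\sigma_1\cup_2\cong\ell_2\ell_3\ell_0^{-1}\{-1\}\cong
q^2\ell_1^{-1}\{-1\}\cong\sigma_2^{-1}\cup_1.$$
The relations with caps follow by transposition.

For a curl, regard $\cup$ as a sheaf on the centre of the blow-up. The
conormal bundle of the centre has determinant $q^3\ell_1\ell_2^{-1}$. So the
pullback of $\cup$ to $X$ has two cohomology sheaves, both on $X_{ex}$:
$\ell_2$ in degree $0$, and $q^3\ell_1(X_{ex})\cong q^2\ell_2'$ in
cohomological degree $-1$. The first has zero direct image on $Y'$. Hence
$$\sigma^{-1}\cup\cong q^2\cup[1]\{-1\}=\cup\{-2\}.$$
With the preceding relations this evaluates all curls.

Finally, $\cap\,\ell_{n+1}\cup$ is the direct image from
$\PP(E_n|_{x=x_s})$ of a complex whose cohomology is $\ell_{n+2}$ and
$q\ell_{n+1}[1]$. The first term is acyclic on the fibres, and $q[1]=\{-3\}$.
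This proves (c). Part (d) is Grothendieck duality for the divisor $Y^\cup$.
$\square$

\vspace{0.1in}

{\bf A deformation.} For a closed diagram $D$, let $Z(D)$ be the fibre product
of all its correspondences. It is quasi-smooth and proper over $B$. It carries
the product $\mathcal L(D)$ of the line bundles, to which we add a shift
$\{3\}$ for each component, and it maps to $B\times_QB$.

For a pointed formal affine space $\mathcal X$ over the $x$-line, let
$\Gamma(\mathcal X)$ be the space of sections trivialized away from
$\Delta=0$. Its value on a simplicial commutative $\cO_B$-algebra $\Lambda$ is
the homotopy fibre of
$$\mathcal X(\Lambda[x])\lra\mathcal X(\Lambda[x,\Delta^{-1}]).$$
The functor $\Gamma$ preserves products. Let $G$ be the formal group of
$GL(E_0)$ over the $x$-line. A point of $B\times_QB$ is an automorphism of
$E_0$ which is trivialized away from $\Delta=0$. We obtain a map
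$g:Z(D)\to\Gamma(G)$, and we choose its direction so that $g=g_1g_2$ for the
diagram $D_2D_1$. The sum of the residues is a map
$$\Res:\Gamma(\widehat{\mathbb G}_a)\lra\AA^1[-1]=\Spec k[\eta],$$
where $\eta$ has cohomological degree $-1$.

Let $\mathsf e,\mathsf h$ be the endomorphisms of $E_0$ which kill $1$ and
send $y$ to $1$ and to $y$, respectively. They span the Lie algebra of the
stabilizer $G_1\subset G$ of the vector $1$, and they span a complement to
$R\subset\mathrm{End}(E_0)$. Define a function on $G$ by
\begin{equation}\label{F}
F\big(\exp(\alpha\mathsf e)\exp(\beta)\exp(\gamma\mathsf h)\big)
=\alpha+\tr(\phi\beta),\qquad \beta\in R.
\end{equation}
Its differential at the identity is $a\mapsto\tr(\phi a)$. The higher terms
will matter only in Lemma~\ref{moser}. Put
$$f=\Res\circ\Gamma(F)\circ g:\ Z(D)\lra\Spec k[\eta].$$
Here $\eta$ has weight five.

Let $Y$ be the space of an initial segment of some horizontal line, or a fibre
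product of such spaces over $B$, or $B$ itself. The direct image $\mathcal M$
of $\mathcal L(D)$ on $Y$ is a bounded complex with an action of $k[\eta]$.
We define the periodic complex
$$\cK_Y(D)=\mathrm{RHom}_{k[\eta]}(k,\mathcal M)[\hbar^{-1}].$$
For a bounded strict model of $\mathcal M$, this is
$\mathcal M[\hbar^{\pm1}]$ with the differential $d+\hbar\eta$. The operation
commutes with direct images, and with tensor products if $\eta$ acts on them
as $\eta_1+\eta_2$.

\begin{lemma}\label{support}
$\cK_Y(D)$ is supported on the stable chains.
\end{lemma}

\emph{Proof:} We show that near any point of $Z(D)$ where the chain of a full
horizontal line is unstable, $f$ is quasi-smooth. There $\mathcal L(D)$ has
finite flat dimension over $k[\eta]$, and inverting $\hbar$ kills it.

A map $B\times_QB\to\AA^1[-1]$ is determined up to homotopy by a section of
the conormal bundle of $B$ in $Q$. Ours is $a\mapsto\Res\,\tr(\phi a)\,dx$,
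up to sign. Choose locally a function $w$ on $Q$ which vanishes on $B$ and
has this differential. Consider a chain in $Y$ lying over $B$. An element
$a\in\mathrm{End}(E_i)$ gives a tangent vector to $Y$, which moves
$E_i,\dots,E_n$ by $1+\epsilon a$. The lattice $\mathrm{End}(E_i)$ is its own
orthogonal complement for the residue of the trace. So $dw$ vanishes on all
these vectors only if $\phi\in\mathrm{End}(E_i)$.

Thus $H=\{w=0\}\subset Y$ is a smooth divisor near an unstable chain. The
lower and upper halves of $D$ give quasi-smooth schemes $Z^\pm$ mapping to
$H$, and $f$ is the composition
$$Z^-\times_YZ^+\lra H\times_YH\lra\AA^1[-1].$$
The first map is a base change of $Z^-\times Z^+\to H\times H$, hence
quasi-smooth. The second is smooth. $\square$

\vspace{0.1in}

{\bf Factorization.} For $I\subset S$, keeping only the components with
labels in $I$ gives a diagram $D_I$ and spaces $Y_I\to B_I$. Let
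$S=I\sqcup J$. Over the open set where $x_s\ne x_t$ for $s\in I$ and $t\in J$,
a lattice is the same as a pair of lattices. There $Y$, $Z(D)$ and $\Gamma(G)$
are products of the corresponding spaces for $I$ and $J$, and $f$ is a sum.
Each of the bundles $E_{i-1}/E_i$, $E_i|_{x=x_s}$ and $\cO(X_{ex})$ is pulled
back from one factor. These identifications come from Zariski gluing on the
$x$-line, so they are coherently associative and commutative.

A \emph{factorization complex} is a family of periodic complexes $\cK_I$ on
$Y_I$ with such coherent identifications
$\cK_{I\sqcup J}\cong\cK_I\boxtimes\cK_J$ over these open sets. A
\emph{twisted} one is a factorization complex together with an integer
function $\nu$ on the subsets of $S$, with $\nu(\emptyset)=0$. We think of it
as the family $\cK_I\{\nu(I)\}$. The complexes $\cK_{Y_I}(D_I)$ form a twisted
factorization complex, where $\nu$ collects all the shifts, including the
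powers of $q$ in the $\ell_i$. A twisted factorization complex on $B$ is
\emph{neutral} if each member of the family is free on one generator of
degree zero.

\begin{prop}\label{moves}
Each of the following changes $\cK_B(D)$, as a twisted factorization complex,
only by a neutral factor: a framed isotopy, the substitution in
Proposition~\ref{kernels}(c), and the replacement of a mark $\ell_{i+1}^{\pm1}$
by the braid $(\sigma_i\cdots\sigma_1\sigma_1\cdots\sigma_i)^{\pm1}$. The same
holds for $\cK_Y(D)$ if the change takes place away from the segment defining
$Y$.
\end{prop}

\emph{Proof:} Let $K,K'$ be the two sides of a relation in
Proposition~\ref{kernels}(a) or (b), with distinct labels on distinct arcs.
For every $I$, the kernels $K_I$ and $K_I'$ are isomorphic shifted line
bundles on a variety whose only functions are those of $B_I$. The modules
$\cN_I$ of sheaf homomorphisms between them, with the corresponding shifts,
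therefore form a neutral complex, and $K'\cong K\otimes\cN$. The isomorphism
in (c) is canonical and factorizes.

By (b) it remains to erase a mark $\ell_1^{\pm1}$. The vector $1\in E_0$ gives
a section of $\ell_1$ of degree zero, compatible with factorization. It does
not vanish on stable chains, because a proper ideal does not contain $1$.
Apply Lemma~\ref{support}. $\square$

\section{The point at infinity}

{\bf Truncation.} For a periodic complex $K$, let $K_{\le c}$ be the
subcomplex spanned by the homogeneous $v$ such that $v$ and $dv$ both lie in
degrees at most $c$. Put
$$\rho K=\bigoplus_c K_{\le c}\,\delta^c\subset K[\delta^{\pm1}].$$
Its cohomology is the free $k[\delta]$-module on the cohomology of $K$. So
$\rho$ preserves quasi-isomorphisms, and the evident product makes it a
symmetric monoidal functor.

Apply $\rho$ to sections over the invariant affine open subsets of $Y$. The
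map $a\mapsto a\delta^{\deg a}$ identifies $\cO_Y[\delta]$ with $\rho\cO_Y$,
and $\rho$ commutes with inverting homogeneous functions. So a periodic
complex $\cK$ on $Y$ gives a periodic complex $\rho\cK$ on the stack
$$\rho Y=(Y\times\AA^1)/\Gm,$$
where the group records $c$. On the open part $\delta\ne0$ it is $\cK$.

\vspace{0.1in}

{\bf Extension.} Blow up $(\PP^1)^S$ along the loci
$\{x_s=\infty\text{ for }s\in I\}$, in order of decreasing $|I|$, and take the
fourth root stack along each boundary divisor. The result is a smooth proper
toric stack $\ol B\supset B$, with a boundary divisor $\partial_I$ for every
nonempty $I\subset S$. The polar divisor of $x_s$ is
$4\sum_{I\ni s}\partial_I$. Let $\delta_s$ be the equation of
$\sum_{I\ni s}\partial_I$, and $\xi_s=x_s\delta_s^4$. A point of $\ol B$ sorts
the labels into a finite cluster and several clusters at infinity, of
increasing scales.

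For a partition of $S$, consider the open subset of $\ol B$ obtained by
removing the $\partial_I$ which split a block, and the closures of the
diagonals $x_s=x_t$ for $s,t$ in different blocks. These open sets cover
$\ol B$, and the intersection of two lies in the set of the common refinement.
On such a set the labels of a block $J$ have a common $\delta_s$, and
$(\xi_s,\delta_s)$ defines a map to $\rho B_J$.

Given a factorization complex, pull back $\prod_J\rho Y_J$ and
$\boxtimes_J\,\rho\cK_J$ to this open set. Since $\rho$ is symmetric monoidal,
the factorization isomorphisms glue the results to a space $\ol Y\to\ol B$ and
a periodic complex $\ol\cK$ on it. In the twisted case we then tensor with
\begin{equation}\label{twist}
\cO\Big(-\sum_I\big(\nu(S)-\nu(S\setminus I)\big)\partial_I\Big)\{\nu(S)\}.
\end{equation}
Informally, when the labels in $I$ go to infinity, the complex splits into
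that of the remaining diagram and a far factor. We keep the part where the far
factor has degree at most zero. A point of $\ol Y$ is called stable if the
chain of each cluster is stable.

We will need a way to compare line bundles along $\partial_I$. Put
$J=S\setminus I$. In the chart with coordinates $x_s$ for $s\in J$, $\xi_s$
for $s\in I$, and $\delta$, subtract $c$ from the degree. This does not change
the grading over $B$, and it gives $\deg\xi_s=0$ and $\deg\delta=-1$. The twist
(\ref{twist}) was chosen so that the following holds.

\begin{quote}
$(*)$ Let $V$ be a twisted factorization vector bundle. On $\delta=0$, the
bundle $\ol V$ is the product of the member $V_J\{\nu(J)\}$ of the family and
a bundle of degree zero.
\end{quote}

Suppose a line bundle on $\ol Y$ has a generator of degree zero over $Y$, and
that on every boundary divisor there is a fixed point where its fibre has
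degree zero. Near such a point the generator is a homogeneous unit times
$\delta^j$ times a local generator, and comparing degrees gives $j=0$. So the
bundle is trivial. We call this the \emph{degree test}.

\begin{lemma}\label{ext}
(a) Extension commutes with pullback along the map which forgets an unused
label.

(b) There are natural maps $\ol\cK\otimes\ol{\cK'}\to\ol{\cK\otimes\cK'}$. They
are isomorphisms if $\cK'$ is a shifted vector bundle, or if $\cK$ and $\cK'$
use disjoint sets of labels.

(c) For complexes supported on stable chains, the extension is supported on
stable points and commutes with the direct image to the base.

(d) The extension of a neutral complex is trivial.
\end{lemma}

\emph{Proof:} Parts (a) and (b) are local and follow from the corresponding
properties of $\rho$. In (c), the cohomology sheaves of $\rho\cK$ are those of
$\cK$ with $\delta$ adjoined, which gives the support. For the direct image
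there is nothing to prove where $\delta\neq0$. Where $\delta=0$, all $\xi_s$ in
the block are nonzero. The curve $\Spec R$ is smooth away from $x=0$, so the
stable locus is finite over this part of the base. Hence the cohomology sheaves
have no higher direct images, and the natural map $\rho\pi_*\cK\to\pi_*\rho\cK$
is an isomorphism. Part (d) follows from $(*)$ and the degree test. $\square$

\vspace{0.1in}

We define
$$\Theta'(D)=H^*\big(\ol B,\ol{\cK_B(D)}\big).$$
By Proposition~\ref{moves} and Lemma~\ref{ext}, an isotopy of diagrams induces
an isomorphism of $\Theta'$, determined by the sequence of moves up to a
nonzero scalar. From now on, equalities between maps on $\Theta'$ are
understood up to nonzero scalars.

The map $\varpi:\ol B_{S\cup\{\mu\}}\to\ol B_S$ is flat. Its fibres are chains
of orbifold projective lines, one line for each cluster. Thus
$\varpi_*\cO=\cO$, and unused labels do not affect $\Theta'$.

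\vspace{0.1in}

{\bf Meridians.} Let $D_m$ be obtained from $D$ by adding a round circle of
framing $m$ and with a new label $\mu$. Let it go around the first $n\ge0$
strands of some horizontal line, and let $Y$ be the space of these strands.
By Proposition~\ref{moves}, the circle can be replaced by the bundle
$$V_m=q^{-n-m}E_n|_{x=x_\mu}.$$
Put $\cE_m=\varpi_*\ol{V_m}$, a perfect complex on $\ol Y$. Lemma~\ref{ext} and
the projection formula give
\begin{equation}\label{fubini}
\Theta'(D_m)\cong H^*\big(\ol Y,\ \ol{\cK_Y(D)}\otimes\cE_m\big).
\end{equation}
Only a neighbourhood of the stable points matters here. By
Propositions~\ref{kernels}(a) and~\ref{moves}, the marks
$$\Pi=\bigotimes_{i=1}^nq^{-1}\ell_i$$
are equivalent to a positive framed full twist of the $n$ strands.

\begin{prop}\label{meridian}
(a) $\det\cE_m\cong q^{c(m)}\,\ol\Pi^{\,-1}$, where $c(m)=(m-m^2)/2-1$.

(b) Near the stable points, $\cE_1\cong\ol\Pi^{\,-1}\{-2\}$ and
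$\cE_{-1}\cong\ol\Pi\{9\}$.

(c) Near the stable points there is a distinguished triangle
$$\cO\{7\}\lra\cE_m\lra\cE_{m+1}\{2\}\lra\cO\{2\}.$$

(d) If $n=0$, there is a triangle $\cO\to\cE_0\to\cO\{7\}$, and the first map
of (c) splits it.
\end{prop}

\emph{Proof:} We first compute the fibre of $\cE_m$ at a stable point. On the
fibre of $\varpi$, the extension of the algebra $E_0|_{x=x_\mu}$ is the
structure sheaf of the double cover with coordinate $z$. This cover is a chain
$C_0,C_1,\dots,C_r$, with $C_0=C$ and the other components projective lines.
Its remaining stabilizers have order two and act trivially on all sheaves
below. The lattice $E_n$ extends to an ideal sheaf. Its colength on $C_j$ is
the number $n_j$ of the encircled strands whose labels lie in the $j$-th
cluster.

The divisor in (\ref{twist}) is $m\Xi+\sum_{i=1}^n\Xi_{s_i}$, where
$$\Xi=2\sum_{I\ni\mu}\partial_I,\qquad
\Xi_s=2\sum_{I\cap\{s,\mu\}\ne\emptyset}\partial_I.$$
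These are halves of the polar divisors of $x_\mu$ and $x_\mu-x_s$. Looking at
the zeros of these functions, we see that $\Xi$ has degree one on $C_0$, that
$\Xi_s$ has degree one on the component containing $s$, and that all their
other degrees vanish. So $\ol{V_m}$ is a trivial line bundle on
$C_1,\dots,C_r$ and a torsion-free sheaf of rank one and degree $m$ on $C$.
The fibre of $\cE_m$ is the cohomology of the latter sheaf.

(a) Over $Y$ there is a triangle
$$q^{n+m}\cE_m\lra H^*\big(C,\cO((n+m)\infty)\big)\otimes\cO\lra E_0/E_n.$$
The cohomology of $\cO_C$ has the basis $1\in H^0$, $z\in H^1$. By induction,
the determinant of $H^*(C,\cO(j\infty))$ has weight $j(j+1)/2-1$ for all
$j\in\Z$. Also $\det(E_0/E_n)=q^{n(n-1)/2}\ell_1\cdots\ell_n$, and $\cE_m$ has
rank $m$. This gives (a) over $Y$.

To extend it over $\partial_I$, choose a stable point whose finite cluster
$J=S\setminus I$ is a chain of graded ideals at $x=0$. It is a fixed point. By
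$(*)$ and the first part of the proof, the fibres of $\cE_m$ and $\ol\Pi$ there
are, with their gradings, those for the diagram $D_J$. For $D_J$ the formula
has just been proved. The degree test applies.

(b) The curve $C$ is integral and has trivial dualizing sheaf. So a
torsion-free sheaf of rank one has $(h^0,h^1)=(1,0)$ in degree $1$, and
$(0,1)$ in degree $-1$. Near the stable points, therefore, $\cE_1=\det\cE_1$
and $\cE_{-1}=(\det\cE_{-1})^{-1}[-1]$. Now use $c(1)=-1$ and $c(-1)=-2$.

(c) The equation of $\Xi$ gives a map $\ol{V_m}\to q\ol{V_{m+1}}$. At a stable
point, the cone of the induced map on cohomology is the fibre at $\infty\in C$.
So the cone of $\cE_m\to q\cE_{m+1}$ is a line bundle near the stable points.
By (a) it is $q^{m+1+c(m+1)-c(m)}\cO=q\cO$.

(d) Here $\cE_0=H^*(C,\cO)\otimes\cO$, and the triangle comes from the
submodule $k[x]\cdot1\subset E_0$. The first map of (c) is onto $H^1(C,\cO)$,
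since $H^1(C,\cO(\infty))=0$. $\square$

\vspace{0.1in}

{\bf Local maps.} Suppose a diagram contains a tangle $T$ in a rectangle
adjacent to the wall, and each closed component of $T$ has a label of its own.
A \emph{local map} from $T$ to another such tangle is a finite sequence of
operations inside the rectangle. The allowed operations are those of
Proposition~\ref{moves} and the maps of Proposition~\ref{meridian}(b), (c), (d),
applied through (\ref{fubini}). A local map acts on $\Theta'$ of every diagram
containing $T$.

The unit and the counit in Proposition~\ref{kernels}(d) give the \emph{birth}
of a circle and the \emph{merge} of two components with the same label. They
are maps of twisted factorization complexes. They have degree zero for every
subdiagram, because of the shift $\{3\}$ per component. So they act on
$\Theta'$.

\begin{lemma}\label{commute}
A local map commutes with isotopies, births and merges outside its rectangle,
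and with local maps in a disjoint rectangle.
\end{lemma}

\emph{Proof:} Morphisms of kernels in disjoint places commute. In
(\ref{fubini}), a morphism of kernels outside the rectangle acts on
$\ol{\cK_Y(D)}$, while the maps of Proposition~\ref{meridian} act on the other
factor. These maps are compatible with adding labels, since the isomorphism in
part (a) is unique up to a scalar. For two meridians $\mu,\mu'$, the map
$$\ol B_{S\cup\{\mu,\mu'\}}\lra
\ol B_{S\cup\{\mu\}}\times_{\ol B_S}\ol B_{S\cup\{\mu'\}}$$
only contracts rational components of the fibres over $\ol B_{S\cup\{\mu\}}$,
so it takes $\cO$ to $\cO$. Hence $\Theta'$ is the cohomology of
$\ol\cK\otimes\cE_m\otimes\cE'_{m'}$ on $\ol{Y\times_BY'}$, and the two maps
act on different factors. $\square$

\vspace{0.1in}

{\bf Stacking.} If a closed diagram $D_2$ is placed above $D_1$, then
$Z(D_2D_1)=Z(D_1)\times_BZ(D_2)$. But $F(g_1g_2)\neq F(g_1)+F(g_2)$, so the
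factorization structure of the union is not the product one. The choice
(\ref{F}) lets us repair this.

\begin{lemma}\label{moser}
There is an equivariant map $v:G\times G\to G_1$ over the $x$-line with
$v(1,g_2)=1$ and
$$F(g_1\,vg_2v^{-1})=F(g_1)+F(g_2),\qquad v=v(g_1,g_2).$$
\end{lemma}

\emph{Proof:} Write the decomposition in (\ref{F}) as $g=urt$. Differentiating
the three factors separately, we find that the derivatives of $F$ under left
and right multiplication by $1+\epsilon a$ are
$$\tr(a\,u\phi u^{-1})\qquad\text{and}\qquad\tr(a\,t^{-1}\phi t).$$
Let $g_1=u_1\exp(\beta_1)t_1$ and $r_s=\exp(s\beta_1)$. Put
$F_s(g)=F(r_sg)-s\,\tr(\phi\beta_1)$, and write $r_sg=urt$ with
$u=\exp(\alpha\mathsf e)$ and $t=\exp(\gamma\mathsf h)$. Then
$$\partial_sF_s=\tr\big(\beta_1(u\phi u^{-1}-\phi)\big)$$
lies in the product of the ideals $(\beta_1)$ and $(\alpha,\gamma)$. The
derivative of $F_s$ under conjugation of $g$ by $1+\epsilon a$ is
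$$\tr\big(a\,(r_s^{-1}u\phi u^{-1}r_s-t^{-1}\phi t)\big).$$
It lies in $(\alpha,\gamma)$. Its linear term is $\gamma$ for $a=\mathsf e$ and
$-\alpha$ for $a=\mathsf h$. So these two derivatives generate
$(\alpha,\gamma)$.

We can now use Moser's argument. There is a function $a_s(\beta_1,g)$ with
values in the Lie algebra of $G_1$, vanishing at $\beta_1=0$, along which the
derivative of $F_s$ is $-\partial_sF_s$. It can be taken homogeneous, and
polynomial in $s$ at each order. Integrating order by order in $\beta_1$, we
get $v_1\in G_1$ with $F_1(v_1gv_1^{-1})=F(g)$. Take $v=t_1^{-1}v_1$. Then
$g_1vg_2v^{-1}=u_1r_1(v_1g_2v_1^{-1})t_1$, and (\ref{F}) gives the claim.
$\square$

\begin{prop}\label{kunneth}
There are maps $\kappa:\Theta'(D_1)\otimes\Theta'(D_2)\to\Theta'(D_2D_1)$ which
commute with local maps and births in either diagram. If $D_1$ is empty,
$\kappa$ is the identity. If $D_1$ and $D_2$ have no common label, $\kappa$ is
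an isomorphism.
\end{prop}

\emph{Proof:} The group $\Gamma(G_1)$ acts on $Z(D_2)$ and $\mathcal L(D_2)$
through automorphisms of $E_0$, and it conjugates $g_2$. Acting on the second
factor by $\Gamma(v)(g_1,g_2)$ is an automorphism of $Z(D_1)\times_BZ(D_2)$,
since $g_2\mapsto vg_2v^{-1}$ is invertible. It is compatible with
factorization, and by Lemma~\ref{moser} it turns $f$ into $f_1+f_2$. So
$$\cK_B(D_2D_1)\cong\cK_B(D_1)\otimes\cK_B(D_2)$$
as twisted factorization complexes. Lemma~\ref{ext}(b) gives $\kappa$. For
disjoint label sets, the map
$\ol B_{S_1\sqcup S_2}\to\ol B_{S_1}\times\ol B_{S_2}$ is proper and birational
between smooth stacks. It takes $\cO$ to $\cO$, so $\kappa$ is an isomorphism.

The automorphism does not move $Z(D_1)$ and depends on it only through $g_1$.
Hence $\kappa$ commutes with all operations on $D_1$. On $D_2$, it commutes
with the maps of Proposition~\ref{kernels}, which are natural in $E_0$. It
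commutes with erasing $\ell_1$, because $G_1$ fixes the vector $1$.

It remains to treat the maps of Proposition~\ref{meridian} on $D_2$. Let
$Y^+\supset Y$ be the formal space of chains whose first term $E_0'$ is an
infinitesimal deformation of $E_0$ that contains $1$ and is unchanged away from
$\Delta=0$. An element of $\Gamma(G_1)$ is trivialized away from $\Delta=0$, so
it identifies a chain and its translate as points of $Y^+$. Our isomorphism is
therefore one of twisted factorization complexes on $Y^+$, and it suffices to
extend the maps of Proposition~\ref{meridian} to $\ol{Y^+}$.

The maps in (b) and (c) are canonical once (a) is given. By the filtration
with quotients $E_{i-1}/E_i$, to extend (a) we need only identify the
determinants of cohomology of the twists of $E_0'$ and $E_0$. The quotient
$E_0'/(\cO\cdot1)$ is an infinitesimal deformation of a line bundle on a chain
of rational curves. It has a unique isomorphism with the undeformed bundle
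which is the identity at the far end of the chain. This gives the required
identification, and it also extends (d). $\square$

\section{Surgery}

{\bf Pieces.} Let $\Sigma_g$ be the standard surface of genus $g$ with one
boundary circle. A \emph{piece} is a three-dimensional cobordism from
$\Sigma_g$ to $\Sigma_{g'}$, trivial over the circle. We identify a closed
3-manifold with the complement of its ball, which is a piece from $\Sigma_0$ to
$\Sigma_0$. Stacking such pieces is the connected sum.

As in [MP], a piece is presented by a framed tangle in $D^2\times[0,1]$. The
tangle has $g$ arcs joining consecutive pairs of points at the bottom, $g'$
such arcs at the top, and some closed components. One drills out the arcs and
does surgery on the closed components. Stacking tangles corresponds to gluing
pieces.

Every piece has a presentation, and any two presentations are related by
isotopies and Fenn--Rourke moves. Such a move erases an unknot of framing
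$\pm1$ and gives a framed twist $\mp1$ to the strands through it, arcs
included. This is Kirby calculus for a manifold containing a framed tangle,
see [FR], [RT], [Ro].

For a link diagram with distinct labels, put
$$\Theta(D)=\Theta'(D)\{2b_+-9b_-\}.$$
By Proposition~\ref{meridian}(b), a sequence of the above moves gives a local
map which is an isomorphism of degree zero on $\Theta$. We call it a
\emph{Kirby isomorphism}. We do not require the sequence to realize any
particular diffeomorphism.

\begin{corollary}\label{euler}
Up to isomorphism, $\Theta(D)$ depends only on the surgered manifold $M$. It is
finite-dimensional and its Euler characteristic is $\tau(M)$.
\end{corollary}

\emph{Proof:} The first claim is now clear. Any knot in $M$ becomes a round
circle in a suitable presentation. So Proposition~\ref{meridian}(c) gives an
exact triangle for every surgery triad. If two of its terms are
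finite-dimensional, so is the third, and the Euler characteristics $\chi'$ of
$\Theta'$ satisfy
$$\zeta\chi'(D_{m+1})=\chi'(D_m)+\zeta\chi'(D).$$
The bracket in (\ref{tau}) satisfies the same relation, since a positive curl
multiplies $V$ by $-A^3=\zeta^{-1}$. Thus the class of manifolds for which the
corollary holds contains $S^3$, and contains the third member of a triad
whenever it contains the other two. Such a class contains all closed
3-manifolds [Cu, Proposition 1], [Ni, Theorem 1.4]. $\square$

\vspace{0.1in}

For example, the unknot with framing $m$ gives a shift of
$H^*(C,\cO(m\infty))$. The connected sum of $n$ copies of $S^1\times S^2$ gives
\begin{equation}\label{exterior}
(k\oplus k\{7\})^{\otimes n}.
\end{equation}
This has nothing in negative degrees and is one-dimensional in degree zero.

\vspace{0.1in}

{\bf Rigidity.} A \emph{closure} of a presentation $T$ is a link diagram which
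contains $T$ in a rectangle at the wall, and in which different arcs of $T$ lie
on different components. It describes the gluing of another manifold to the
whole boundary of the piece.

A piece is \emph{standard of rank $r$} if it is the connected sum of a
handlebody and $r$ copies of $S^1\times S^2$, with any parametrization of the
boundary. Its \emph{test closure} glues on the mirror image of that handlebody.

Let $T$ present a standard piece of rank $r$. Let $T_1$ be a presentation with
the same ends, such that inserting it into the test closure of $T$ gives a
connected sum of copies of $S^1\times S^2$, possibly none. A local map from $T$
to $T_1$ is \emph{extremal} if on the test closure it is nonzero of degree
$-7r$.

\begin{prop}\label{rigid}
(a) Any two extremal maps from $T$ to $T_1$ agree on every closure.

(b) If $r=0$, a local map which is surjective on the test closure is extremal.

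(c) All Kirby isomorphisms between two presentations of a handlebody agree on
every closure.
\end{prop}

\emph{Proof:} Bend the lower ends of $T$ upwards on its right, and move the rest
of the closure above it. Next, change the outside by a Kirby isomorphism so
that it begins with the mapping cylinder which makes the parametrization of the
handlebody standard. By Lemma~\ref{commute}, these operations commute with local
maps on $T$. Absorb the bends and the cylinder into $T$ and $T_1$. After a Kirby
isomorphism we may assume that $T$ is a row of cups $U$, with $r$ split unknots
of framing zero below it. Closures now have the form $NT$, and the test closure
is $\ol UT$, where $\ol U$ is the row of caps.

Let $\alpha$ be any local map from $U$ to $T_1$. Let $1\in\Theta(\ol UU)$ be the
result of the births. By Proposition~\ref{kernels}(d), the composition
$$\Theta'(NU)\lra\Theta'(NU\,\ol UU)\lra\Theta'(NU)$$
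is the identity. The first map creates the lowest circles $\ol UU$, with the
labels of the arcs, and the second merges away the middle $U\ol U$. By
Proposition~\ref{kunneth} the first map is $v\mapsto\kappa(1\otimes v)$. Acting
on the lowest $U$, the map $\alpha$ commutes with the merges and with $\kappa$.
Therefore
\begin{equation}\label{yoneda}
\alpha(v)=\mathrm{merge}\ \kappa\big(\alpha(1)\otimes v\big)
\end{equation}
on every closure. So $\alpha$ is determined by $\alpha(1)\in\Theta(\ol UT_1)$.
By (\ref{exterior}), $\alpha$ vanishes if its degree on the test closure is
negative, and it is unique up to a scalar if that degree is zero.

This proves (a) for $r=0$. In general, Proposition~\ref{meridian}(d) writes
$\Theta(NT)$ as a direct sum of $2^r$ shifted copies of $\Theta(NU)$. The
inclusions are local maps. One has degree $7r$ and the others have smaller
degree. An extremal map therefore kills all summands but one, and on that one it
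is determined up to a scalar.

For (b), a nonzero local map has nonnegative degree, and a surjective one must
reach degree zero. Part (c) follows from (a) and (b). $\square$

\section{Cobordisms}

{\bf Heegaard surfaces.} View a closed manifold $M$ as a piece. A \emph{level
surface} is a parametrized connected surface whose boundary is a horizontal
circle and which cuts $M$ into two pieces. It is a \emph{Heegaard surface} if
both pieces are handlebodies. Write $\Sigma<\Sigma'$ if $\Sigma$ lies below
$\Sigma'$. A piece $P\subset M$ bounded by level surfaces, or by faces of $M$, is
\emph{large} if the part below it and the part above it are handlebodies or
empty.

\begin{lemma}\label{poset}
The Heegaard surfaces of $M$ lying in a large piece $P$ form a nonempty,
connected and simply connected poset.
\end{lemma}

\emph{Proof:} Suppose a piece contains disjoint arcs with ends on its lower
boundary. By the existence of Heegaard splittings, we can add more such arcs so
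that the complement of their neighbourhood is a collar of the upper boundary with
1-handles attached. Call such a system of arcs full.

Take a finite family of Heegaard surfaces in $P$. Going through it in increasing
order, choose a full system $K_\Sigma$ for the part of $P$ below each $\Sigma$,
containing $K_{\Sigma'}$ for all $\Sigma'<\Sigma$. By general position the new
arcs can be kept disjoint from all earlier ones. Finally choose a full system
$K$ for $P$ containing all of these.

Let $\Sigma^\flat$ and $\Sigma^\sharp$ be the upper boundaries of suitably nested
thin neighbourhoods of $K_\Sigma$ and of $K$, taken together with the lower
boundary of $P$. They are Heegaard surfaces of $M$. The map
$\Sigma\mapsto\Sigma^\flat$ preserves the order, and
$\Sigma>\Sigma^\flat<\Sigma^\sharp$. So the inclusion of the family is
null-homotopic. $\square$

\vspace{0.1in}

For a Heegaard surface $\Sigma$, choose presentations of the two handlebodies and
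stack them. By Proposition~\ref{rigid}(c) and Lemma~\ref{commute}, the resulting
space $\Theta(M,\Sigma)$ is independent of the choices, up to canonical
isomorphism. If $\Sigma<\Sigma'$, a presentation cut along both surfaces computes
both spaces, and so identifies them. The identification is canonical, because a
Kirby isomorphism of one of the three parts takes place within a handlebody for
either splitting. It is transitive, as one sees by cutting along three surfaces.

Lemma~\ref{poset} for $P=M$ now identifies all the $\Theta(M,\Sigma)$ canonically,
up to scalars. This defines $\Theta(M)$, and diffeomorphisms act on it. A
diffeomorphism supported in a small ball is the identity near some Heegaard
surface, so it acts trivially. Such diffeomorphisms generate the identity
component of the diffeomorphism group. Hence isotopic diffeomorphisms act equally.

Let $P\subset M$ be large, and let $N^+TN^-$ be a presentation of $M$ in which $T$
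presents $P$. Choose a Heegaard surface in $P$ and a Kirby isomorphism from $T$ to
a presentation cut along it. We call the resulting isomorphism
$$\Theta(N^+TN^-)\cong\Theta(M)$$
\emph{admissible for $P$}. By the connectedness in Lemma~\ref{poset}, any two
admissible isomorphisms differ by a Kirby isomorphism of $T$. So there is only one
if $P$ is a handlebody. An isomorphism admissible for $P$ is admissible for any
large $P'\supset P$, when the presentation is cut along the boundaries of both.

\vspace{0.1in}

{\bf Handles.} Let $\Sp\subset M$ be a framed sphere of dimension $0$, $1$ or $2$,
nonseparating in the last case. Let $M(\Sp)$ be the result of surgery. A
\emph{carrier} of $\Sp$ is a large piece $P\supset\Sp$ of the form listed below. In
each case we also list a \emph{model map}, which is a local map from a presentation
of $P$ to one of $P(\Sp)$.

\begin{itemize}
\item For a $0$-sphere, $P$ is a handlebody. The model map adds a split unknot of
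framing zero by $\cO\to\cE_0$. On every closure it is injective of degree $0$.
\item For a circle, $P$ is obtained from a tubular neighbourhood of $\Sp$ by
attaching 1-handles. Choose a presentation in which $\Sp$ is a round circle of
framing $m$. The model map is $\cO\{7\}\to\cE_m$.
\item For a $2$-sphere, $P$ is standard of rank one and $\Sp=\mathrm{pt}\times S^2$.
The model map removes a split unknot of framing zero by $\cE_0\to\cO\{7\}$. On every
closure it is surjective of degree $-7$.
\end{itemize}

All model maps are extremal. Only the circle needs an argument. If $P$ has genus
$n$, the test closures of the triad are connected sums of $n$, $n-1$ and $n-1$
copies of $S^1\times S^2$. The terms of the exact triangle have dimensions
\begin{equation}\label{dims}
2^n,\qquad 2^{n-1},\qquad 2^{n-1}.
\end{equation}
So the model map is surjective, and Proposition~\ref{rigid}(b) applies.

Composing a model map with admissible isomorphisms for $P$ and $P(\Sp)$ gives
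$$\Theta(\Sp):\Theta(M)\lra\Theta(M(\Sp)).$$

\begin{prop}\label{handle}
The map $\Theta(\Sp)$ is independent of all choices.
\end{prop}

\emph{Proof:} Composition with Kirby isomorphisms preserves extremality. So for a
fixed carrier the claim is Proposition~\ref{rigid}(a). If $P\subset P'$ are
carriers, a model map for $P$ is one for $P'$, and they give the same map.

Call a carrier thin if it is a regular neighbourhood of the union of the bottom
face, $\Sp$ and some arcs. Thin carriers exist, by the argument with full systems.
Given two of them, put their arcs in general position, shrink the neighbourhoods and
add more arcs. This connects the two by inclusions of carriers. An arbitrary carrier
contains one which is a regular neighbourhood of its lower boundary, $\Sp$ and some
arcs. Adding the handlebody below gives a carrier again, and this one contains a thin
carrier. $\square$

\begin{prop}\label{sum}
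If a level disc cuts $M$ into $M_1$ and $M_2$, then $\kappa$ induces an isomorphism
$\Theta(M_1)\otimes\Theta(M_2)\cong\Theta(M)$. It commutes with diffeomorphisms and
with the maps $\Theta(\Sp)$ in either factor.
\end{prop}

\emph{Proof:} Choose Heegaard surfaces in the lower piece $M_1$ and in the upper piece
$M_2$. The region between them is a large handlebody in $M$. Compose $\kappa$ with its
unique admissible isomorphism. This is independent of the presentations, since $\kappa$
commutes with Kirby isomorphisms. If we move the first surface up or the second down,
the region shrinks, and the isomorphism admissible for the smaller region is admissible
for the larger. So by Lemma~\ref{poset} the result is independent of the surfaces. In
particular it commutes with diffeomorphisms.

For $\Sp\subset M_2$, choose a carrier $P$ containing the bottom face of $M_2$, and take
the second Heegaard surface in $P$. The union of $P$ with the upper handlebody of $M_1$
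is a carrier in $M$. The model map for $P$ is a model map for it, and the isomorphisms
used above are admissible for it. Now apply Proposition~\ref{kunneth}. For
$\Sp\subset M_1$ use a carrier containing the top face of $M_1$. $\square$

\vspace{0.1in}

{\bf Proof of Theorem~\ref{main}.} Part (1) is Corollary~\ref{euler}.

\emph{Functoriality.} Removing a neighbourhood of the framed arc turns a cobordism into
one between pieces, trivial over the boundary. We use Juh\'asz's presentation
[J, Theorem 1.7], relative to the boundary as in its version for sutured manifolds. The
generators are diffeomorphisms and surgeries on framed spheres as above. The relations
are these:

(i) diffeomorphisms compose, and isotopic ones are equal;

(ii) surgery is natural for diffeomorphisms, and is unchanged when the framed sphere is
reflected in both factors;

(iii) surgeries on disjoint spheres commute, when all four manifolds are connected;

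(iv) if $\Sp'\subset M(\Sp)$ meets the belt sphere of $\Sp$ once transversally, the two
surgeries compose to the cancelling diffeomorphism.

We have proved (i), and (ii) follows from Proposition~\ref{handle}.

For (iii), suppose first that one of the spheres has dimension $0$ or $2$. Join it to the
bottom face by two arcs avoiding the other sphere, one from each point or from each side.
A regular neighbourhood is bounded by a level disc which separates the two spheres, and
Proposition~\ref{sum} applies. If both spheres are circles, choose a large handlebody $P$
obtained from their tubular neighbourhoods by attaching 1-handles. It and its surgeries
are carriers for all four maps, so both compositions are given by local maps from $P$ to
$P(\Sp)(\Sp')$. On the test closure of $P$ all four maps are surjective, by
(\ref{dims}). The two compositions are therefore extremal, and they agree.

In (iv) everything takes place in a ball, which can be cut off by a level disc. By
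Proposition~\ref{sum} we may take $M=S^3$, and we only need the composition to be nonzero.
The middle manifold is $S^1\times S^2$. A 1-handle maps onto degree $0$ of its homology.
The cancelling 2-handle is surjective of degree $0$, by (\ref{dims}) with $n=1$. A 2-handle
along the unknot with framing zero is injective by the exact triangle, and maps onto degree
$7$. The cancelling 3-handle is surjective of degree $-7$. Both compositions are nonzero.

So $\Theta$ is a functor up to scalars. The degree formula is additive, and it gives $0$ and
$-7$ for 1-handles and 3-handles. A 2-handle has degree $7$ on $\Theta'$. It changes $b_\pm$
by $\frac12(1-b_1(M')+b_1(M)\pm\sigma(W))$, and the formula follows. This proves (2). Part (3)
follows from Proposition~\ref{sum}.

\emph{The triangle.} Choose a carrier $P$ of the knot. Its two surgeries are carriers of the
dual knots, along which the other two 2-handles are attached. The three maps of
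Proposition~\ref{meridian}(c) are local maps between these handlebodies. By (\ref{dims}), each
is surjective on the test closure of its source. So each is extremal and equals the
corresponding 2-handle map. This proves (5).

\emph{Duality.} The product of the piece $M$ with an interval gives a cobordism from $M\#(-M)$
to $S^3$, with $\chi=\sigma=0$. By (2) and (3) it gives a pairing
$$\Theta(M)\otimes\Theta(-M)\lra k$$
of degree $-7b_1(M)$. A cobordism $W$ from $M$ to $M'$ can also be read as one from $-M'$ to
$-M$. The two maps are adjoint up to a nonzero scalar. Indeed, both resulting pairings of
$\Theta(M)$ with $\Theta(-M')$ are induced by $W$ itself, viewed as a cobordism from $M\#(-M')$
to $S^3$.

Reading the cobordisms of a triad backwards gives those of the triad with reversed orientations.
By (5) and the five lemma, if the pairing is perfect for two members of a triad, it is perfect
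for the third. It is perfect for $S^3$, hence for every $M$, as in Corollary~\ref{euler}. This
proves (4). $\square$

\section{References}

\noindent
[AG] D.~Arinkin and D.~Gaitsgory, Singular support of coherent sheaves and the geometric
Langlands conjecture, \emph{Selecta Math.} {\bf 21} (2015).

\noindent
[BN] D.~Bar-Natan, Khovanov's homology for tangles and cobordisms, \emph{Geom. Topol.}
{\bf 9} (2005).

\noindent
[BFN] D.~Ben-Zvi, J.~Francis and D.~Nadler, Integral transforms and Drinfeld centers in derived
algebraic geometry, \emph{J. Amer. Math. Soc.} {\bf 23} (2010).

\noindent
[BR] R.~Bezrukavnikov and S.~Riche, Affine braid group actions on derived categories of Springer
resolutions, arXiv:1101.3702.

\noindent
[BHMV] C.~Blanchet, N.~Habegger, G.~Masbaum and P.~Vogel, Three-manifold invariants derived from
the Kauffman bracket, \emph{Topology} {\bf 31} (1992).

\noindent
[CK1] S.~Cautis and J.~Kamnitzer, Knot homology via derived categories of coherent sheaves I,
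sl(2) case, arXiv:math/0701194.

\noindent
[CK2] S.~Cautis and J.~Kamnitzer, Knot homology via derived categories of coherent sheaves IV,
coloured links, arXiv:1410.7156.

\noindent
[CF] L.~Crane and I.~Frenkel, Four-dimensional topological quantum field theory, Hopf categories,
and the canonical bases, \emph{J. Math. Phys.} {\bf 35} (1994).

\noindent
[Cu] L.~Culler, 3-manifolds modulo surgery triangles, arXiv:1410.3755.

\noindent
[DGNPY] M.~Dedushenko, S.~Gukov, H.~Nakajima, D.~Pei and K.~Ye, 3d TQFTs from Argyres--Douglas
theories, arXiv:1809.04638.

\noindent
[EQ] B.~Elias and Y.~Qi, An approach to categorification of some small quantum groups II,
arXiv:1302.5478.

\noindent
[FR] R.~Fenn and C.~Rourke, On Kirby's calculus of links, \emph{Topology} {\bf 18} (1979).

\noindent
[GNR] E.~Gorsky, A.~Negu\c{t} and J.~Rasmussen, Flag Hilbert schemes, colored projectors and
Khovanov--Rozansky homology, \emph{Adv. Math.} {\bf 378} (2021).

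\noindent
[J] A.~Juh\'asz, Defining and classifying TQFTs via surgery, arXiv:1408.0668.

\noindent
[JTZ] A.~Juh\'asz, D.~Thurston and I.~Zemke, Naturality and mapping class groups in Heegaard Floer
homology, \emph{Mem. Amer. Math. Soc.} {\bf 273} (2021).

\noindent
[Kh1] M.~Khovanov, An invariant of tangle cobordisms, \emph{Trans. Amer. Math. Soc.} {\bf 358}
(2006).

\noindent
[Kh2] M.~Khovanov, Hopfological algebra and categorification at a root of unity: the first steps,
arXiv:math/0509083.

\noindent
[KQ] M.~Khovanov and Y.~Qi, An approach to categorification of some small quantum groups,
\emph{Quantum Topol.} {\bf 6} (2015).

\noindent
[KL] Y.-H.~Kiem and J.~Li, Localizing virtual cycles by cosections, \emph{J. Amer. Math. Soc.}
{\bf 26} (2013).

\noindent
[LP] Y.~Lekili and T.~Perutz, Fukaya categories of the torus and Dehn surgery,
\emph{Proc. Natl. Acad. Sci. USA} {\bf 108} (2011).

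\noindent
[MO] C.~Manolescu and P.~Ozsv\'ath, Heegaard Floer homology and integer surgeries on links,
arXiv:1011.1317.

\noindent
[MP] S.~Matveev and M.~Polyak, A geometrical presentation of the surface mapping class group and
surgery, \emph{Comm. Math. Phys.} {\bf 160} (1994).

\noindent
[MN] G.~Moore and I.~Nidaiev, The partition function of Argyres--Douglas theory on a four-manifold,
arXiv:1711.09257.

\noindent
[Ni] Y.~Ni, Generation of sutured manifolds, arXiv:2502.02808.

\noindent
[OR] A.~Oblomkov and L.~Rozansky, Knot homology and sheaves on the Hilbert scheme of points on the
plane, arXiv:1608.03227.

\noindent
[QRSW] Y.~Qi, L.-H.~Robert, J.~Sussan and E.~Wagner, Colored Khovanov homology theories at prime
roots of unity, arXiv:2610.01122.

\noindent
[QS] Y.~Qi and J.~Sussan, On some $p$-differential graded link homologies, arXiv:2009.06498.

\noindent
[RT] N.~Reshetikhin and V.~Turaev, Invariants of 3-manifolds via link polynomials and quantum
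groups, \emph{Invent. Math.} {\bf 103} (1991).

\noindent
[Ro] J.~Roberts, Kirby calculus in manifolds with boundary, \emph{Turkish J. Math.} {\bf 21} (1997).

\noindent
[W] E.~Witten, Quantum field theory and the Jones polynomial, \emph{Comm. Math. Phys.} {\bf 121}
(1989).

\end{document}
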